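# The homology of current algebras on surfaces up to twice the dual Coxeter number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a complex simple Lie algebra with dual Coxeter number $h$, and let $A$ be the coordinate ring of a smooth affine surface. We compute $H_i(\mathfrak g\otimes A)$ in terms of the cyclic homology of $A$ for all $i<2h$. The answer is the one predicted by Feigin and Loday, and the bound is sharp for every $\mathfrak g$ and every surface. For the affine plane, the relative cohomology is freely generated in this range by the classes of central extensions, and we find the first relations. As a corollary we obtain a proof of the Cachazo–Douglas–Seiberg–Witten conjecture that does not use the classification. We also answer negatively Feigin's question whether his cocycles generate the cohomology in all degrees for smooth $A$.

## 1. Introduction

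Throughout, $\mathfrak g$ is a complex simple Lie algebra, $h\ge2$ is its **dual** Coxeter number, and $1=m_1<m_2\le\cdots$ are its exponents.

For a commutative unital algebra $A$, the central extensions of $\mathfrak g\otimes A$ are described by Kassel's formula $H_2(\mathfrak g\otimes A)=HC_1(A)=\Omega^1_A/dA$ [Ka]. Zusmanovich [Z] extended this to Lie algebras with one-dimensional root spaces. The underlying problem is to express all of $H_*(\mathfrak g\otimes A)$ through cyclic homology. Feigin [F] constructed a natural map, recalled in §5,
$$
\Phi:H_*(\mathfrak g\otimes A)\longrightarrow \mathcal F_*(A):=\operatorname{Sym}\Big(\bigoplus_k HC^{(m_k)}_{*-1}(A)\Big).
$$
Here $HC^{(m)}$ is the Hodge component of weight $m$, and $\operatorname{Sym}$ is taken in the graded sense. In Teleman's formulation [T3], Loday's conjecture says that $\Phi$ is bijective. Feigin's weaker question asks whether, for smooth $A$, the dual of $\Phi$ is surjective.

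### Previous results

* Third homology was studied by Cathelineau [Ca]. For classical $\mathfrak g$, the homology is known in a stable range by Loday–Quillen, Tsygan and Loday–Procesi [L, Ch. 10]. For $\mathfrak{sl}_N$ this range is $i\le N$.
* For smooth affine curves, $\Phi$ is bijective [GL, F, T2]. The strong Macdonald theorem of Fishel–Grojnowski–Teleman [FGT] treats $\mathbb C[x]/(x^n)$.
* Teleman [T3] showed that $\Phi$ is not bijective for $\mathfrak{sl}_2[x,y]$. He left Feigin's question open; see also [Ch, §1].
* The Cachazo–Douglas–Seiberg–Witten (CDSW) conjecture describes one finite-dimensional subalgebra of $H^*(\mathfrak g[x,y],\mathfrak g)$. It was proved for classical types in [CDSW, Wi, E] and for $G_2$ in [EK]. Kumar [Ku] proved its generation statement uniformly. The remaining exceptional types were treated case by case by Cederwall and Ferretti [CF].

### New results

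Let $X=\operatorname{Spec}A$ be a smooth affine surface. By [L, §4.6], $\mathcal F_*(A)$ is the free graded-commutative algebra on

* $\Omega^1_A/dA$ in degree $2$, and $H^0_{dR}(X)$ in degree $3$;
* $H^j_{dR}(X)$ in degree $2m_k+1-j$, for $k\ge2$ and $j=0,1,2$.

Define $\mu:\mathcal F_{2h}(A)\to(\Omega_A^2)^{\otimes_A h}$ by projecting to $\operatorname{Sym}^h(\Omega^1_A/dA)$ and sending $\omega_1\cdots\omega_h$ to $d\omega_1\otimes\cdots\otimes d\omega_h$.

**Theorem A.** *For every simple $\mathfrak g$ and every smooth affine surface,*
$$
\Phi:H_i(\mathfrak g\otimes A)\xrightarrow{\ \sim\ }\mathcal F_i(A)\qquad\text{for all } i\le 2h-1 .
$$
*In degree $2h$ there is an exact sequence*
$$
H_{2h}(\mathfrak g\otimes A)\xrightarrow{\ \Phi\ }\mathcal F_{2h}(A)\xrightarrow{\ \mu\ }(\Omega^2_A)^{\otimes h}\longrightarrow0 .
$$

For $\mathfrak{sl}_N$ this extends the stable range from $N$ to $2N-1$. For $E_8$ it gives the homology through degree $59$. It applies in particular to the double loop algebras $\mathfrak g[s^{\pm1},t^{\pm1}]$.

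For the plane we prove more. Put $R=\mathbb C[x,y]$. Give $x,dx$ weight $(1,0)$ and $y,dy$ weight $(0,1)$. Cohomology is taken weight by weight, and a dual space is given the same weight as the original. Define functionals $S_{ij}$ on $\Omega^2_R$ by $\omega=\sum S_{ij}(\omega)x^iy^j\,dx\wedge dy$. The central extension cocycles $(uf,vg)\mapsto(u,v)S_{ij}(df\wedge dg)$ define a homomorphism
$$
\phi:\mathcal S:=\mathbb C[S_{ij}:i,j\ge0]\longrightarrow H^*(\mathfrak g[x,y],\mathfrak g).
$$
Here $S_{ij}$ has degree $2$ and weight $(i+1,j+1)$. Write $S=S_{00}$ and $S(x,y)=\sum S_{ij}x^iy^j$.

**Theorem B.**

1. *The map $\phi$ is bijective in degrees $\le2h-1$. In weights $(a,b)$ with $\min(a,b)<h$ it is bijective in all degrees.*
2. *Its kernel in degree $2h$ is spanned by the coefficients of $S(x,y)^h$.*
3. *$H^i(\mathfrak g[x,y],\mathfrak g)$ vanishes in weight $(a,b)$ if $i>2b$. The subalgebra on which $i=2b$ is*
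$$\mathbb C[S_{00},S_{10},S_{20},\dots]\big/\big(\text{coefficients of }S(x,0)^h\big).$$

**Corollary C (the CDSW conjecture).** *Let $\mathcal A$ be the quotient of $\bigwedge(\mathfrak g\oplus\mathfrak g)$ by the ideal generated by the three copies of $\mathfrak g$ in degree two that are dual to the Lie bracket. Then $\mathcal A^{\mathfrak g}=\mathbb C[S]/(S^h)$.*

**Theorem D.** *Feigin's question has a negative answer.*

1. *For $\mathfrak{sl}_3\otimes\mathbb C[x,y]$, the map $\Phi$ is not injective.*
2. *For $\mathfrak{so}_8\otimes\mathbb C[x,y,z]$, it is not injective in degree $6<2h$. So Theorem A does not extend to threefolds.*

### Method

The homology of the universal central extension of $\mathfrak g[x,y]$ in $y$-weight $b$ is a coherent sheaf on the space of degree $b$ divisors on the $x$-line. These sheaves factorize, in the spirit of [BD], so the first nonzero homology is supported on the small diagonal. Local cohomology and the Garland–Lepowsky theorem then bound its $x$-weight from above, while the symmetry $x\leftrightarrow y$ bounds it from below. The two bounds lead to an inequality $(n-1)(n-h)\ge0$. The root $n=1$ accounts for $S$, and the root $n=h$ for the relation $S^h=0$.

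## 2. One variable

Let $\theta$ be the highest root and $\rho$ the half-sum of the positive roots. Normalize the invariant form by $(\theta,\theta)=2$. Then $(\rho,\theta)=h-1$, and $\sum_{\alpha>0}(\gamma,\alpha)^2=h(\gamma,\gamma)$ for every weight $\gamma$.

Put $\mathfrak a=x\mathfrak g[x]$. The relative Chevalley–Eilenberg complex of a $\mathfrak g[x]$-module $M$ is $C_*(\mathfrak g[x],\mathfrak g;M)=(\bigwedge\mathfrak a\otimes M)_{\mathfrak g}$. All our modules are locally finite over $\mathfrak g$, so this complex is exact in $M$.

Let $\mathcal P$ be the set of dominant weights $\lambda$ with $\lambda+\rho\in W\rho+hQ^\vee$, where $Q^\vee$ is the lattice spanned by the long roots. For $\lambda\in\mathcal P$ and $\alpha>0$ put $k_\alpha=\lfloor(\lambda+\rho,\alpha)/h\rfloor$.

**Theorem (Garland–Lepowsky [GL]).** *We have $H_*(\mathfrak a)=\bigoplus_{\lambda\in\mathcal P}V_\lambda$. The summand $V_\lambda$ has highest weight vector $\bigwedge_{\alpha>0}\bigwedge_{j=1}^{k_\alpha}e_\alpha x^j$. Its degree $\ell=\ell(\lambda)$ and its $x$-weight $w=w(\lambda)$ satisfy*
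$$
\lambda=\sum k_\alpha\alpha,\qquad \ell=\sum k_\alpha,\qquad 2w=\sum k_\alpha(k_\alpha+1),\qquad 2hw=(\lambda,\lambda+2\rho).\tag{1}
$$

In particular each $H_\ell(\mathfrak a)$ is finite-dimensional, and $H_*(\mathfrak a)^{\mathfrak g}=\mathbb C$.

**Lemma 2.1.** *Suppose that $\lambda\in\mathcal P$ and $V_\lambda\subset\mathfrak g^{\otimes n}$. Then $\ell\le 2n(1-1/h)$. If moreover $2n\le w+1$, then one of the following holds:*

* *(a) $n\le1$ and $w=n$;*
* *(b) $n=h$, $\lambda=h\theta$, $w=2h-1$ and $\ell=2h-2$;*
* *(c) $n>h$ and $\ell\ge2h-1$.*

*Proof.* The weight $n\theta-\lambda$ is a sum of positive roots.

Apply Cauchy–Schwarz to $(\lambda,\lambda)=\sum k_\alpha(\lambda,\alpha)$. This gives $(\lambda,\lambda)\le h\sum k_\alpha^2$. By (1),
$$h\sum k_\alpha^2+h\ell=(\lambda,\lambda)+2(\lambda,\rho).$$
Hence $h\ell\le2(\lambda,\rho)\le2n(h-1)$, which is the first claim.

If $n\le1$, then $\lambda=n\theta$ and (a) holds. Let $n\ge2$ and $2n\le w+1$, and put $s=(\lambda,\theta)\le2n$. Since $\lambda+2\rho$ is strictly dominant,
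$$
2h(2n-1)\le2hw=(\lambda,\lambda+2\rho)\le (n\theta,\lambda+2\rho)=n(s+2h-2)\le n(2n+2h-2).\tag{2}
$$
The last term minus the first is $2(n-1)(n-h)$. So $n\ge h$.

If $n=h$, equality holds throughout (2). Then $\lambda=h\theta$ and $w=2h-1$. Also $k_\alpha=(\theta,\alpha)$, so $\ell=2(\theta,\rho)=2h-2$.

If $n>h$, then (2) gives $s\ge2h+2-2h/n>2h$. Thus $(\lambda+\rho,\theta)\ge3h$ and $k_\theta\ge3$. The roots with $(\alpha,\theta)=1$ form $h-2$ pairs $\{\alpha,\theta-\alpha\}$, because $\sum_{\alpha>0}(\alpha,\theta)=2h-2$. Each pair has $k_\alpha+k_{\theta-\alpha}\ge k_\theta-1\ge2$. So $\ell\ge3+2(h-2)=2h-1$. ∎

The next lemma is a level-zero form of Teleman's factorization theorem [T1]. We give a direct proof. By an evaluation module at $z$ we mean a finite-dimensional $\mathfrak g$-module on which $\mathfrak g[x]$ acts through $x\mapsto z$.

**Lemma 2.2.** *Let $z_1,\dots,z_k\in\mathbb C$ be distinct. Let $K_i$ be a bounded complex of $\mathfrak g[x]$-modules whose homology is a finite iterated extension of evaluation modules at $z_i$. Then the coproduct*
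$$
C_*\Big(\mathfrak g[x],\mathfrak g;\bigotimes_iK_i\Big)\longrightarrow\bigotimes_iC_*(\mathfrak g[x],\mathfrak g;K_i)
$$
*is a quasi-isomorphism.*

*Proof.* By exactness we may assume that each $K_i$ is an evaluation module. Translate so that $z_1=0$, and put $M=(K_2\otimes\dots\otimes K_k)^*$. It suffices to show that the cup product
$$
H^*(\mathfrak a)\otimes H^*(\mathfrak a;M)^{\mathfrak g}\longrightarrow H^*(\mathfrak a;M)\tag{3}
$$
is bijective, where now all cochains are allowed. Indeed, we can then tensor with $K_1^*$, take invariants, and induct on $k$.

Put $\mathfrak a_m=x^m\mathfrak g[x]$ and $\mathcal H^q=\varinjlim_m H^q(\mathfrak a_m;M)$. The loop algebra $\mathfrak g[x^{\pm1}]$ acts on $M$, and $[\mathfrak gx^{-j},\mathfrak a_{m+j}]\subset\mathfrak a_m$. So it acts by Lie derivatives on $\varinjlim_m C^*(\mathfrak a_m;M)$, and hence on $\mathcal H^q$.

*This action on $\mathcal H^q$ is trivial.* The Cartan subalgebra of $\mathfrak g$ acts diagonalizably on $\mathcal H^q$ with finitely many weights. Let $v\ne0$ have weight $\gamma$, and let $\alpha$ be any root. By Cartan's homotopy formula, $(e_\alpha x^j)v=0$ for large $j$. So $v$ is a highest weight vector of a finite-dimensional module over the triple $(e_\alpha x^j,\alpha^\vee,e_{-\alpha}x^{-j})$, and $\gamma(\alpha^\vee)\ge0$. This holds for all roots, so $\gamma=0$. Therefore all the $e_\alpha x^j$ act by zero, and they generate the loop algebra.

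Now take the direct limit over $m$ of the Hochschild–Serre spectral sequences of the ideals $\mathfrak a_m\subset\mathfrak a$. The action on $\mathcal H^q$ is trivial, and $\varinjlim H^p(\mathfrak a/\mathfrak a_m)=H^p(\mathfrak a)$ because $H_p(\mathfrak a)$ is finite-dimensional. So the limit is
$$
E_2^{pq}=H^p(\mathfrak a)\otimes\mathcal H^q\Longrightarrow H^{p+q}(\mathfrak a;M).
$$
It is $\mathfrak g$-equivariant, and its invariants are exactly the column $p=0$. That column therefore survives and equals $H^*(\mathfrak a;M)^{\mathfrak g}$. The spectral sequence is $H^*(\mathfrak a)$-linear, so it degenerates and (3) is bijective. ∎

## 3. The universal central extension of $\mathfrak g[x,y]$

Let $\widehat L=\mathfrak g[x,y]\oplus\Omega_R^2$, with $\Omega^2_R$ central and
$$[uf,vg]=[u,v]fg+(u,v)\,df\wedge dg .$$
Let $C=C_*(\widehat L,\mathfrak g)$, with homology $H$. Write $C(b)$ and $H_i(b)$ for the parts of $y$-weight $b$, and $H_i^{a,b}$ for the part of weight $(a,b)$.

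Polynomial vector fields on the plane act on $C$. Interchanging $x$ and $y$ gives $H_i^{a,b}\cong H_i^{b,a}$. By Garland–Lepowsky, $H(0)=\mathbb C$, in degree $0$ and weight $(0,0)$. Also $H^{1,1}=0$, since in that weight the complex is the isomorphism $(\mathfrak gx\otimes\mathfrak gy)_{\mathfrak g}\to\mathbb C\,dx\wedge dy$.

**Theorem 3.1.** *If $(a,b)\ne(0,0)$ and $H_i^{a,b}\neq0$, then*
$$a,b\ge h\qquad\text{and}\qquad 2h-1\le i\le(2-1/h)\,b .$$
*Moreover $\dim H_{2h-1}^{a,b}\le1$ for all $a,b$.*

### 3.1. Symmetric polynomials and local cohomology

Write $\widehat L=\mathfrak g[x]\ltimes\mathfrak n$, where $\mathfrak n=\bigoplus_{j\ge1}\mathfrak n_j$ and
$$\mathfrak n_j=(\mathfrak g\,y^j\oplus\mathbb C\,y^{j-1}dx\wedge dy)\otimes\mathbb C[x].$$
Let $N(b)$ be the $y$-weight $b$ part of $C_*(\mathfrak n)$. It is a bounded complex of $\mathfrak g[x]$-modules, and $C(b)=C_*(\mathfrak g[x],\mathfrak g;N(b))$.

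For $b\ge1$ let $\Sigma_b$ be the ring of symmetric polynomials in $b$ variables, with power sums $p_k$ and graded maximal ideal $\mathfrak m$. Its closed points are the effective divisors of degree $b$ on the line.

If $j_1+\dots+j_r=b$, then $\mathfrak n_{j_1}\otimes\dots\otimes\mathfrak n_{j_r}$ is a finite free $\mathbb C[x_1,\dots,x_r]$-module. The vector field $x^ky\partial_y$ acts on it as multiplication by $\sum_s j_sx_s^k$. This is the image of $p_k$ under the finite homomorphism $\Sigma_b\to\mathbb C[x_1,\dots,x_r]$ corresponding to $(x_s)\mapsto\sum j_s[x_s]$. These vector fields are derivations of $\widehat L$ that kill $\mathfrak g[x]$. Hence $N(b)$ and $C(b)$ are complexes of graded $\Sigma_b$-modules, with $p_k$ acting as $x^ky\partial_y$.

Let $G(b)=R\Gamma_{\mathfrak m}C(b)$, indexed homologically. It is the tensor product of $C(b)$ with the stable Koszul complex on $p_1,\dots,p_b$.

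**Lemma 3.2.** *The total homology $H(b)$ is finitely generated over $\Sigma_b$. If $H_\ell(G(b))$ is nonzero in $x$-weight $a-1$, then there are $n$ and $\lambda\in\mathcal P$ with*
$$
V_\lambda\subset\mathfrak g^{\otimes n},\qquad \ell(\lambda)=\ell,\qquad n\le b,\qquad a\le w(\lambda)-n+1.\tag{4}
$$
*The part of $H_*(G(h))$ of $x$-weight $h-1$ has dimension at most one.*

*Proof.* Filter $N(b)$ by the number $n\le b$ of noncentral factors. The differential of $N(b)$ lowers $n$, and so does the central term in the action of $\mathfrak g[x]$. The graded pieces are therefore finite sums of direct summands of modules
$$\mathfrak g^{\otimes n}\otimes\mathcal O,\qquad \mathcal O=\mathbb C[x_1,\dots,x_r],\quad r\ge n .$$
Here $\mathfrak g[x]$ acts on the $s$-th copy of $\mathfrak g$ through $x\mapsto x_s$. The module lies in homological degree $r$. Its generators have $x$-weight $r-n$, one for each factor $dx$.

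The complex $C_*(\mathfrak g[x],\mathfrak g;\mathfrak g^{\otimes n}\otimes\mathcal O)$ consists of nonnegatively graded free $\mathcal O$-modules. Modulo $(x_1,\dots,x_r)$ its homology is $(H_*(\mathfrak a)\otimes\mathfrak g^{\otimes n})_{\mathfrak g}$, which is finite-dimensional. So it is homotopy equivalent to a minimal complex with terms $(H_*(\mathfrak a)\otimes\mathfrak g^{\otimes n})_{\mathfrak g}\otimes\mathcal O$. This proves finite generation.

The local cohomology of $\mathcal O$ at $\mathfrak m$ is $(x_1\cdots x_r)^{-1}\mathbb C[x_1^{-1},\dots,x_r^{-1}]$, in cohomological degree $r$. Thus each copy of $V_\lambda$ in $\mathfrak g^{\otimes n}$ contributes in degree $\ell(\lambda)+r-r$. It contributes in $x$-weights at most $w(\lambda)+(r-n)-r$, with the top weight occurring once. This gives (4).

If $a=b=h$, then (4) implies $2n\le w+1$, and only case (b) of Lemma 2.1 is possible. The only piece with $n=h$ is $\bigwedge^h(y\mathfrak g[x])$. The weight $h-1$ is then the top weight, and $V_{h\theta}$ occurs once in $\mathfrak g^{\otimes h}$. ∎

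### 3.2. Factorization

**Lemma 3.3.** *Suppose that $D=\sum_{s=1}^kb_s[z_s]$ lies in the support of $H_j(b)$, with the $z_s$ distinct and all $b_s\ge1$. Then $j=j_1+\dots+j_k$ for some $j_s$ with $H_{j_s}(b_s)\neq0$ for every $s$.*

*Proof.* Put $\Sigma'=\bigotimes_s\Sigma_{b_s}$ and $D'=(b_s[z_s])_s$. The ring $\Sigma'$ is finite and free over $\Sigma_b$, and is étale over it at $D'$. Vector fields act by coderivations, so the coproducts give $\Sigma'$-linear chain maps
$$
N(b)\otimes_{\Sigma_b}\Sigma'\to\bigotimes_sN(b_s),\qquad C(b)\otimes_{\Sigma_b}\Sigma'\to\bigotimes_sC(b_s).\tag{5}
$$

The first map becomes an isomorphism after completion at $D'$. To see this, note that the completion of $\mathfrak n_{i_1}\otimes\dots\otimes\mathfrak n_{i_r}$ at $D$ is the sum of its completions at the points $(x_t)$ with $\sum i_t[x_t]=D$. These points correspond to the ways of distributing the $r$ factors into $k$ groups of $y$-weights $b_1,\dots,b_k$. The coproduct is the sum over the same distributions, and the claim follows on antisymmetrizing.

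Let $\mathrm{Kos}_s$ be the Koszul resolution of the residue field of $\Sigma_{b_s}$ at $b_s[z_s]$, built from the power sums centered at $z_s$. Put $K_s=N(b_s)\otimes_{\Sigma_{b_s}}\mathrm{Kos}_s$. The homology of $K_s$ is finite-dimensional, and is graded with $x-z_s$ of degree one. So it is an iterated extension of evaluation modules at $z_s$.

By the previous paragraph, $N(b)\otimes_{\Sigma_b}\bigotimes_s\mathrm{Kos}_s\to\bigotimes_sK_s$ is a quasi-isomorphism of complexes of $\mathfrak g[x]$-modules. By Lemma 2.2, the second map in (5) is then a quasi-isomorphism on derived fibers at $D'$. Both sides have finitely generated homology. By Nakayama's lemma the map is a quasi-isomorphism after localizing at $D'$. The lemma now follows from flatness and the Künneth formula over $\mathbb C$. ∎

Let $k_j(b)$ be the largest number of distinct points of a divisor in the support of $H_j(b)$, or $0$ if the support is empty. The support has dimension at most $k_j(b)$. Put
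$$\overline H_i^{a,b}=H_i^{a,b}\big/p_1H_i^{a-1,b}.$$

**Lemma 3.4.** *Let $b\ge1$, and suppose that $k_{i+s}(b)\le s+1$ for all $s\ge0$. Then $\overline H_i^{a,b}$ is a subquotient of the part of $H_{i-1}(G(b))$ of $x$-weight $a-1$.*

*Proof.* Put $M=H_i(b)$. On $M$, the operator $\partial_x$ is locally nilpotent and $[\partial_x,p_1]=y\partial_y=b$. If $p_1v=0$, then $p_1\partial_x^kv=-kb\,\partial_x^{k-1}v$ for all $k\ge1$, which forces $v=0$. So $p_1$ is injective on $M$.

By hypothesis $M$ is supported on the line of divisors $b[z]$, on which $p_1$ is a coordinate. Hence
$$H^1_{\mathfrak m}(M)=M[p_1^{-1}]/M\ \supset\ p_1^{-1}M/M .$$
The part of $p_1^{-1}M/M$ of $x$-weight $a-1$ is $\overline H_i^{a,b}$.

Consider the spectral sequence $H^p_{\mathfrak m}(H_j(b))\Rightarrow H_{j-p}(G(b))$. No differential enters the column $p=1$. The differentials leaving $H^1_{\mathfrak m}(M)$ land in subquotients of $H_{\mathfrak m}^{s+2}(H_{i+s}(b))$ with $s\ge1$. These groups vanish, because the support of $H_{i+s}(b)$ has dimension at most $s+1$. So $H^1_{\mathfrak m}(M)$ survives. ∎

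### 3.3. Proof of Theorem 3.1

If $H_i(b)\ne0$, then $\overline H_i^{a,b}\ne0$ for the least $x$-weight $a$ that occurs. Note also that when $a\ge b$, condition (4) implies $2n\le w+1$, so the trichotomy of Lemma 2.1 applies.

**Step 1: $H(b)=0$ for $0<b<h$.** Induct on $b$. By Lemma 3.3 we have $k_j(b)\le1$ for all $j$, so Lemma 3.4 applies in every degree. Suppose $\overline H_i^{a,b}\ne0$. Symmetry and the induction hypothesis give $a\ge b$. Lemma 3.2 gives (4) with $n\le b<h$. So case (a) of Lemma 2.1 holds, and $a=b=1$. This contradicts $H^{1,1}=0$.

By symmetry, every nonzero weight of $H$ has $a,b\ge h$.

**Step 2: the upper bound on $i$.** Induct on $b\ge h$, and let $i>(2-1/h)b$. By Lemma 3.3 and the induction hypothesis, $k_j(b)\le1$ for all $j\ge i$. If $H_i(b)\ne0$, then Lemmas 3.4, 3.2 and 2.1 give $i-1\le2b(1-1/h)$. Since $b\ge h$, this implies $i\le(2-1/h)b$, a contradiction.

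**Step 3: the lower bound on $i$.** Let $q$ be the least positive integer with $H_q\ne0$. If there is none, or if $q\ge2h$, we are done. Assume $q\le2h-1$. Lemma 3.3 gives $k_{q+s}(b)\le(q+s)/q\le s+1$, so Lemma 3.4 applies with $i=q$.

Suppose $\overline H_q^{a,b}\neq0$ with $a\ge b$. Then (4) holds with $\ell=q-1\le2h-2$, which excludes case (c) of Lemma 2.1. Case (a) is excluded because $a\ge h\geq 2$. Case (b) gives $a=b=h$ and $q=2h-1$.

Therefore $\dim H_q^{a,b}\le\dim H_q^{a-1,b}$ whenever $a\ge b$ and $(a,b)\ne(h,h)$. Symmetry and induction on $a+b$ give
$$\dim H_q^{a,b}\le\dim H_q^{h,h}=\dim\overline H_q^{h,h}\le1,$$
where the last inequality is Lemma 3.2. Since $H_q\ne0$, we have $\overline H_q^{h,h}\ne0$, and so $q=2h-1$. ∎

## 4. Proofs of Theorem B and Corollary C

Let $B=C^*(\mathfrak g[x,y],\mathfrak g)$. The cocycles $S_{ij}$ make $B$ a dg $\mathcal S$-module. The complex $C^*(\widehat L,\mathfrak g)$ is the Koszul complex computing $B\otimes^{\mathbf L}_{\mathcal S}\mathbb C$.

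Since $\mathcal S$ is connected for the weight grading, $B$ has a minimal semifree resolution, built by adjoining generators one weight at a time:
$$
(\mathcal S\otimes\mathcal Y,\delta)\xrightarrow{\ \sim\ }B,\qquad \delta\mathcal Y\subset\mathcal S_+\otimes\mathcal Y,\qquad \mathcal Y\cong H^*(\widehat L,\mathfrak g)=\mathbb C\oplus\mathcal Y_+ .
$$
The inclusion of $\mathcal S\otimes\mathbb C$ induces $\phi$.

Call $2b-i$ the *defect* of an element of degree $i$ and weight $(a,b)$. On $\mathcal S$ the defect is even and nonnegative, and the part of defect zero is $\mathcal S_0=\mathbb C[S_{00},S_{10},\dots]$. By Theorem 3.1, the defect on $\mathcal Y_+$ is at least $b/h\ge1$. It equals $1$ exactly on the part $\mathcal Y(h)$ of $y$-weight $h$, which lies in degree $2h-1$.

**The relation $S^h=0$.** For $N>\dim\mathfrak g$ the cochain $S^N$ is zero, because $S$ lies in the exterior algebra of $(\mathfrak gx\oplus\mathfrak gy)^*$. So for large $N$, the element $S^N\otimes1$ is the boundary of an element of weight $(N,N)$ and defect $1$.

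All elements of defect $1$ lie in $\mathcal S_0\otimes\mathcal Y(h)$, and both factors have only weights with $a\ge b$. So those of weight $(N,N)$ lie in $S^{N-h}\otimes\mathcal Y^{h,h}$. Hence $S^N=S^{N-h}\delta\eta$ for some $\eta\in\mathcal Y^{h,h}$. This gives $\delta\eta=S^h$, and so $\phi(S^h)=0$.

**Parts (1) and (2).** The kernel of $\phi$ is stable under $\partial_x$ and $\partial_y$. So it contains all coefficients of $S(x,y)^h$. These are nonzero elements of $\mathcal S^{2h}$, one in each weight $(a,b)$ with $a,b\ge h$.

On the other hand, $\mathcal Y_+$ starts in degree $2h-1$. So the kernel of $\phi$ in degree $2h$ is the image of $\delta:\mathcal Y^{2h-1}\to\mathcal S^{2h}$, and $H^{2h-1}(B)$ is the kernel of the same map. By Theorem 3.1, $\mathcal Y^{2h-1}$ has dimension at most one in each weight with $a,b\ge h$, and vanishes in all other weights. Therefore $\delta$ maps $\mathcal Y^{2h-1}$ isomorphically onto the span of the coefficients of $S(x,y)^h$.

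This proves (2), and shows that $H^{2h-1}(B)=0$. The rest of (1) holds because $\mathcal Y_+$ vanishes in degrees below $2h-1$ and in weights with $\min(a,b)<h$.

**Part (3).** There are no elements of negative defect. The cohomology of defect zero is $\mathcal S_0/(\delta\mathcal Y(h))$, and $\delta\mathcal Y(h)$ is spanned by the coefficients of $S(x,0)^h$. ∎

**Proof of Corollary C.** As observed in [EK], $\mathcal A^{\mathfrak g}$ is the part of $H^*(B)$ with $i=a+b$. Indeed, these cochains are the invariants of $\bigwedge(\mathfrak gx\oplus\mathfrak gy)^*$, and they are all closed. The coboundaries come from cochains with one factor dual to $\mathfrak gx^2$, $\mathfrak gxy$ or $\mathfrak gy^2$, so they are the invariants of the defining ideal.

By Theorem B(3) and symmetry, a nonzero class with $i=a+b$ has $a=b$ and $i=2b$. The part with $a=b$ of the algebra in Theorem B(3) is $\mathbb C[S]/(S^h)$. ∎

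## 5. Proof of Theorem A

### 5.1. Feigin's map

Consider the dg algebra $C^*(\mathfrak g\otimes A;\Omega_A^*)$, with trivial action on the coefficients and with the total differential. The identity map of $\mathfrak g\otimes A$ is a $\mathfrak g$-valued element $c$ of degree one. Viewed as a connection, it has curvature $dc$, where $d$ is the de Rham differential.

Let $P$ be an invariant polynomial of degree $m+1$. Its Chern–Simons form is a universal linear combination of the terms $P(c,(dc)^p,[c,c]^{m-p})$. Its total differential is $P(dc,\dots,dc)$, which takes values in $\Omega_A^{m+1}$. So the Chern–Simons form defines a chain map
$$
C_*(\mathfrak g\otimes A)\longrightarrow\mathcal D_m(A):=(\Omega^0_A\to\dots\to\Omega_A^m),
$$
where $\Omega^p_A$ has degree $2m+1-p$. For smooth $A$, the homology of $\mathcal D_m(A)$ is $HC^{(m)}_{*-1}(A)$ [L, §4.6].

Choose basic invariants, and extend these maps to a map of dg coalgebras
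$$
\Phi:\mathsf C(A):=C_*(\mathfrak g\otimes A)\longrightarrow \mathsf F(A):=\operatorname{Sym}\Big(\bigoplus_k\mathcal D_{m_k}(A)\Big).
$$
This is Feigin's map [F, T3]. Both $\mathsf C$ and $\mathsf F$ turn finite products of algebras into tensor products, compatibly with $\Phi$.

Let $\overline{\mathsf C}$ and $\overline{\mathsf F}$ be the parts of positive degree, and put $Q(A)=\operatorname{cone}(\overline{\mathsf C}(A)\to\overline{\mathsf F}(A))$. We also write $Q(X)$. We will show that $H_i(Q(X))=0$ for $i<2h$, and compute $H_{2h}(Q(X))$.

Let $\mathfrak t=\langle\partial_x,\partial_y\rangle$. Call a $\mathfrak t$-module *acyclic* if its higher $\mathfrak t$-cohomology vanishes.

**Lemma 5.1.** *The homology of $Q(R)$ lies in degrees $\ge2h$ and in weights with $a,b\ge h$. The map $\mu$ induces $H_{2h}(Q(R))\cong(\Omega^2_R)^{\otimes h}$. For every locally nilpotent $\mathfrak t$-module $M$, the module $H_i(Q(R))\otimes M$ is acyclic.*

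*Proof.* By the Poincaré lemma, the cohomology of $\mathsf F(R)$ is the tensor product of $\mathcal S$ with an exterior algebra on generators of weight zero and degrees $2m_k+1$. By Hochschild–Serre,
$$H^*(\mathfrak g[x,y])=H^*(\mathfrak g)\otimes H^*(\mathfrak g[x,y],\mathfrak g).$$
The exterior generators map to the transgressions of the basic invariants, which freely generate $H^*(\mathfrak g)$. On $\mathcal S$ the dual of $\Phi$ is $\phi$, once the quadratic invariant is suitably scaled. So the dual of $\Phi$ is the tensor product of an isomorphism with $\phi$. The first two assertions now follow from Theorem B(1) and (2).

Vector fields act on $E=H_i(Q(R))$, whose weight spaces are finite-dimensional. Put $e=x^2\partial_x$. In weight $(a,b)$ we have $\partial_x\circ e=e\circ\partial_x+2a$, with $a>0$. The nonzero eigenvalues of $e\circ\partial_x$ in weight $(a,b)$ are eigenvalues of $\partial_x\circ e$ in weight $(a-1,b)$. By induction, all eigenvalues of $\partial_x\circ e$ are positive. So $\partial_x$ is surjective on $E$.

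The same argument shows that $\partial_y$ is surjective on $\ker\partial_x$. Hence $E$ is acyclic. Finally, $M$ is a union of finite iterated extensions of trivial modules, so $E\otimes M$ is acyclic. ∎

### 5.2. Completion along diagonals

We use an algebraic version of the Gelfand–Fuks diagonal filtration [Fu].

Let $Y$ be a smooth affine surface. Each term of $Q(Y)$ is a finite sum of direct summands of spaces $U\otimes\Omega^*(Y^T)$, where $T$ is a nonempty finite set and $U$ is finite-dimensional. The summands are obtained by fixing the form degree in each factor and by symmetrizing or antisymmetrizing. The differential is built, independently of $Y$, from partial de Rham differentials and from restrictions along the diagonals $Y^{T'}\to Y^T$ given by surjections $T\to T'$.

Suppose we are given closed subsets $Z(T)\subset Y^T$ that these diagonal maps preserve. Completing each $\Omega^*(Y^T)$ along $Z(T)$ then gives a new complex. We use two cases.

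* Take $Y=X$, and let $Z(T)$ consist of the tuples with at most $k$ distinct entries. Call the result $Q^{(k)}$.
* Let $\pi:I\to J$ be a surjection of nonempty finite sets. Take $Y=X\times I$. Let $Z(T)$ consist of the tuples $(x_t,i_t)$ in which every element of $I$ occurs and $x_t$ depends only on $\pi(i_t)$. Call the result $Q_\pi$.

When $|I|=1$ we have $Q_\pi=Q^{(1)}$. Put
$$
E_\pi=\operatorname{cone}\big(\overline{\mathsf C}(R)^{\otimes I}\to\overline{\mathsf F}(R)^{\otimes I}\big)^{\mathfrak t^J},
$$
where the $j$-th copy of $\mathfrak t$ acts diagonally on the factors indexed by $\pi^{-1}(j)$. This is a complex of $GL_2^J$-modules, graded by total weight.

**Lemma 5.2.** *The complex $Q_\pi$ is complete for a descending filtration $\mathrm{Fil}^w$, $w\ge0$. The homology of $\mathrm{gr}^wQ_\pi$ is the space of sections of a vector bundle on $X^J$. This bundle is associated, through the frame bundle, with the part of $H_*(E_\pi)$ of total weight $w$.*

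*Proof.* The set $Z(T)$ is a disjoint union of copies of $X^J$, one for each surjection $T\to I$. Filter by the powers of the ideal generated by the functions vanishing on $Z(T)$ and by all one-forms. Partial de Rham differentials and restrictions preserve this filtration, and they are $\mathcal O(X^J)$-linear on the associated graded.

On each copy of $X^J$, the associated graded is $\operatorname{Sym}(\mathcal N^*)\otimes\Omega^*_{X^T}|_{X^J}$, where $\mathcal N$ is the normal bundle. Its fiber at $(x_j)$ is the space of polynomial forms on the tangent space of $X^T$ that are invariant under translation by $\prod_jT_{x_j}X$. Our operations induce the corresponding operations on these forms.

The part of $Q(\mathbb A^2\times I)$ in which every label occurs is $\operatorname{cone}(\overline{\mathsf C}(R)^{\otimes I}\to\overline{\mathsf F}(R)^{\otimes I})$. So $\mathrm{gr}\,Q_\pi$ is the complex of sections of the bundles associated with $E_\pi$. Since $X^J$ is affine, taking sections commutes with homology. ∎

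By completeness, if $H_i(E_\pi)=0$ then $H_i(Q_\pi)=0$.

**Lemma 5.3.** *If $|I|=1$, then $H_*(E_\pi)=H_*(Q(R))^{\mathfrak t}$. If $|I|\ge2$, then $H_i(Q_\pi)=0$ for $i\le2h+|I|-|J|$.*

*Proof.* Consider a tensor product of $Q(R)$ with $r-1$ further factors, each equal to $\overline{\mathsf C}(R)$ or $\overline{\mathsf F}(R)$. Its terms are acyclic $\mathfrak t$-modules by the Poincaré lemma, and its homology is acyclic by Lemma 5.1. So taking $\mathfrak t$-invariants commutes with homology. The case $r=1$ is the first assertion.

The homology of $\overline{\mathsf C}(R)$ and of $\overline{\mathsf F}(R)$ starts in degree $2$. So the $\mathfrak t$-invariants of the above product have homology only in degrees $\ge2h+2(r-1)$.

Factor $\overline{\mathsf C}(R)^{\otimes I}\to\overline{\mathsf F}(R)^{\otimes I}$ into maps that change one tensor factor at a time. The $\mathfrak t^J$-invariants of the cone of such a map form a tensor product over the fibers of $\pi$. One fiber, say of size $r$, contains $Q(R)$ and was treated above. Any other fiber gives a complex lying in degrees at least the size of that fiber. So the homology lies in degrees at least
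$$2h+2(r-1)+(|I|-r)=2h+|I|+r-2 .$$
If $|I|\ge2$, then $r+|J|\ge3$, and this number exceeds $2h+|I|-|J|$. ∎

**Lemma 5.4.** *The map $H_i(Q(X))\to H_i(Q^{(1)})$ is bijective for $i\le2h$.*

*Proof.* Fix $k$ so large that $Q(X)$ and $Q^{(k)}$ agree in degrees $\le2h+1$.

For a partition $\kappa$ of $T$, let $\Delta_\kappa\subset X^T$ be the corresponding diagonal. Write $\kappa<\kappa'$ if $\kappa'$ is strictly coarser than $\kappa$. Write $\widehat\Omega_Z$ for the completion of $\Omega^*(X^T)$ along $Z$. Let $\mathcal U$ be a set of partitions closed under coarsening, and put $Z(\mathcal U)=\bigcup_{\kappa\in\mathcal U}\Delta_\kappa$. We claim that the following complex, indexed by chains in $\mathcal U$, is exact:
$$
0\to\widehat\Omega_{Z(\mathcal U)}\to\prod_{\kappa_0}\widehat\Omega_{\Delta_{\kappa_0}}\to\prod_{\kappa_0<\kappa_1}\widehat\Omega_{\Delta_{\kappa_1}}\to\prod_{\kappa_0<\kappa_1<\kappa_2}\widehat\Omega_{\Delta_{\kappa_2}}\to\cdots\tag{6}
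$$

If $\mathcal U$ has a finest element, prepending it to chains gives a contracting homotopy. Otherwise $\mathcal U=\mathcal U_1\cup\mathcal U_2$ for two smaller sets closed under coarsening. Every chain lies in one of them, and $Z(\mathcal U_1)\cap Z(\mathcal U_2)=Z(\mathcal U_1\cap\mathcal U_2)$. Exactness then follows by induction from the Mayer–Vietoris sequence
$$0\to\widehat\Omega_{Z\cup Z'}\to\widehat\Omega_Z\oplus\widehat\Omega_{Z'}\to\widehat\Omega_{Z\cap Z'}\to0,$$
which is exact by the Artin–Rees lemma.

Take for $\mathcal U$ the partitions with at most $k$ blocks. Then (6) is compatible with partial de Rham differentials and with restriction to diagonals. So it gives a resolution of $Q^{(k)}$ of length less than $k$.

A chain $\kappa_0<\dots<\kappa_p$ is the same as a diagram of surjections $T\to I_0\to\dots\to I_p$, up to isomorphism, in which no $I_s\to I_{s+1}$ is bijective. Hence the $p$-th term of the resolution is a finite sum of complexes $(Q_\pi)^\Gamma$. The sum is over isomorphism classes of diagrams $I_0\to\dots\to I_p$, with composite $\pi$ and automorphism group $\Gamma$.

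We have $p\le|I_0|-|I_p|$. By Lemma 5.3, each summand with $|I_0|\ge2$ contributes to the total complex only in homological degrees $\ge2h+1$. The one remaining summand is the quotient complex $Q^{(1)}$. ∎

### 5.3. End of the proof

Lemmas 5.1–5.3 describe the homology of $\mathrm{gr}^wQ^{(1)}$. It vanishes in degrees below $2h$, and it vanishes entirely for $w<2h$. The $\mathfrak t$-invariants of $(\Omega_R^2)^{\otimes h}$ are spanned by $(dx\wedge dy)^{\otimes h}$. So the homology in degree $2h$ is $(\Omega_A^2)^{\otimes h}$ for $w=2h$, and zero for other $w$.

By completeness and Lemma 5.4, $H_i(Q(X))=0$ for $i<2h$, and there is an injection
$$
\nu:H_{2h}(Q(X))\hookrightarrow H_{2h}\big(Q^{(1)}/\mathrm{Fil}^{2h+1}\big)=(\Omega^2_A)^{\otimes h}.
$$

*The composite $\mathcal F_{2h}(A)\to H_{2h}(Q(X))\to(\Omega^2_A)^{\otimes h}$ is $\mu$.* Choose formal coordinates at a point $z\in X$. Taylor expansion gives a filtered chain map from $Q^{(1)}$ to the completion of $Q(R)$ by total weight. On the associated graded, it is evaluation at $z$ followed by the inclusion $Q(R)^{\mathfrak t}\subset Q(R)$. So the value at $z$ of $\nu(\xi)$ is the component of weight $2h$ in the expansion of $\xi$. The map $\mu$ commutes with Taylor expansion, so the claim follows from Lemma 5.1.

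*The map $\mu$ is surjective.* Let $a,b,f\in A$ and $\omega=da\wedge db$. In $(\Omega_A^2)^{\otimes2}$,
$$f\,\omega\otimes\omega=\big(d(fa)\wedge db\big)\otimes\omega-(df\wedge db)\otimes(a\omega).$$
All four two-forms on the right are exact. Since $h\ge2$, the image of $\mu$ contains $A\,\omega^{\otimes h}$. As $a$ and $b$ vary, these sections have no common zero, so they generate $(\Omega^2_A)^{\otimes h}$.

Thus $\nu$ is bijective, and $\mathcal F_{2h}(A)\to H_{2h}(Q(X))$ is surjective. Theorem A follows from the long exact sequence of the cone. ∎

## 6. Proof of Theorem D

Both parts use the fact that classes built from the invariant bilinear form are fixed by every automorphism of $\mathfrak g$.

**Part (1).** Let $\mathfrak g=\mathfrak{sl}_3$ and $\sigma(u)=-u^{T}$. By the proof of Lemma 5.1, it suffices to show that $\phi$ is not surjective. We show that $\sigma$ acts nontrivially on $H^*(\mathfrak g[x,y],\mathfrak g)$.

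For $\tau\in\{1,\sigma\}$, let $\chi_\tau(q)$ be the alternating trace of $\tau$ on this cohomology, with $q$ recording total weight. Computing on cochains gives, for $0<q<1$,
$$
\chi_\tau(q)=\int_{SU(3)}\prod_{k\ge1}\det(1-q^k\tau\operatorname{Ad}g)^{k+1}\,dg
=\int_{SU(3)}\exp\Big(-\sum_{n\ge1}\frac{c_n(q)}{(1-q)^2}\operatorname{tr}\big((\tau\operatorname{Ad}g)^n\big)\Big)dg,
$$
where $c_n(q)=\frac1n(1-q)^2\big((1-q^n)^{-2}-1\big)$. The traces are real and bounded. As $q\to1$ we have $c_n(q)\to n^{-3}$. Also $0\le c_n(q)\le2n^{-3}$, because $(1-q^n)/(1-q)\ge nq^{(n-1)/2}$. Laplace's principle therefore gives
$$
\lim_{q\to1}(1-q)^2\log\chi_\tau(q)=M_\tau:=\max_g\Big(-\sum_{n\ge1}\frac{\operatorname{tr}\big((\tau\operatorname{Ad}g)^n\big)}{n^3}\Big).
$$

The trace of $\sigma^n$ is $8$ for even $n$ and $-2$ for odd $n$. Taking $g=1$ gives $M_\sigma\ge\frac34\zeta(3)$.

For $\tau=1$ we have $\operatorname{tr}\big((\operatorname{Ad}g)^n\big)=|\operatorname{tr}g^n|^2-1$. Put $t=\operatorname{tr}g$, so that $\operatorname{tr}g^3=t^3-3|t|^2+3$. If $|t|^2\le\frac13$, then $|\operatorname{tr}g^3|\ge3-4|t|^2$, and so $|\operatorname{tr}g^3|^2\ge9-24|t|^2$. Hence in all cases
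$$|t|^2+\tfrac1{27}|\operatorname{tr}g^3|^2\ge\tfrac13 .$$
It follows that $M_1\le\zeta(3)-\frac13$.

Since $\zeta(3)<\frac43$, we get $M_1<M_\sigma$. So $\chi_1\ne\chi_\sigma$, and $\sigma$ acts nontrivially.

**Part (2).** The following class is an odd analogue of Wallach's example of a diagonal invariant of $W(D_4)$ that is not generated by polarizations [Wa].

Let $\mathfrak g=\mathfrak{so}_8$ and $A=\mathbb C[x,y,z]$. The exponents are $1,3,3,5$. For $m\ge3$, the complex $\mathcal D_m(A)$ has homology only in degree $2m+1\ge7$. So in degree $6$ the image of the dual of $\Phi$ comes from the bilinear form, and is fixed by $O_8$.

Let $c_x,c_y,c_z$ be the matrix-valued one-cochains that extract the coefficients of $x,y,z$. Using the polarized Pfaffian, put
$$\beta=\operatorname{Pf}\big(c_x,\,c_y,\,c_z,\,(c_xc_yc_z)_{\mathrm{skew}}\big).$$
This is a relative cochain whose degree equals its total weight, so it is a cocycle. A reflection in $O_8$ sends $\beta$ to $-\beta$.

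Restrict to the abelian subalgebra $\mathfrak h\otimes A$, where $\mathfrak h$ is the standard block-diagonal Cartan subalgebra. Let $\xi_i,\eta_i,\zeta_i$, for $1\le i\le4$, be the anticommuting coordinates of $c_x,c_y,c_z$. Then $\beta$ restricts to a nonzero multiple of
$$\sum_{s\in \mathfrak S_4}\xi_{s(1)}\,\eta_{s(2)}\,\zeta_{s(3)}\;\xi_{s(4)}\,\eta_{s(4)}\,\zeta_{s(4)} .$$
The monomials are distinct, so the sum is nonzero. An abelian Lie algebra has no nonzero coboundaries, so $[\beta]\ne0$. Since $[\beta]$ is not fixed by $O_8$, it is not in the image of the dual of $\Phi$. ∎

## References

[BD] A. Beilinson, V. Drinfeld, *Chiral Algebras*, AMS Colloq. Publ. 51, 2004.

[Ca] J.-L. Cathelineau, Homologie de degré trois d'algèbres de Lie simples déployées étendues à une algèbre commutative, *Enseign. Math.* 33 (1987).

[CDSW] F. Cachazo, M. Douglas, N. Seiberg, E. Witten, Chiral rings and anomalies in supersymmetric gauge theory, arXiv:hep-th/0211170.

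[CF] M. Cederwall, G. Ferretti, The chiral ring of $D=4$, $\mathcal N=1$ SYM with exceptional gauge groups, *Fortschr. Phys.* (2014).

[Ch] C.-M. Chang, Super-Chevalley restriction and relative Lie algebra cohomology over the $2|3$ algebra, arXiv:2604.23549.

[E] P. Etingof, On the Cachazo–Douglas–Seiberg–Witten conjecture for simple Lie algebras, II, arXiv:math/0312452.

[EK] P. Etingof, V. Kac, On the Cachazo–Douglas–Seiberg–Witten conjecture for simple Lie algebras, arXiv:math/0305175.

[F] B. Feigin, On the cohomology of the Lie algebra of vector fields and of the current algebra, *Selecta Math. Soviet.* 7 (1988).

[FGT] S. Fishel, I. Grojnowski, C. Teleman, The strong Macdonald conjecture and Hodge theory on the loop Grassmannian, *Ann. of Math.* 168 (2008).

[Fu] D. Fuks, *Cohomology of Infinite-Dimensional Lie Algebras*, Consultants Bureau, 1986.

[GL] H. Garland, J. Lepowsky, Lie algebra homology and the Macdonald–Kac formulas, *Invent. Math.* 34 (1976).

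[Ka] C. Kassel, Kähler differentials and coverings of complex simple Lie algebras extended over a commutative algebra, *J. Pure Appl. Algebra* 34 (1984).

[Ku] S. Kumar, On the Cachazo–Douglas–Seiberg–Witten conjecture for simple Lie algebras, *J. Amer. Math. Soc.* 21 (2008); arXiv:math/0412201.

[L] J.-L. Loday, *Cyclic Homology*, 2nd ed., Springer, 1998.

[T1] C. Teleman, Lie algebra cohomology and the fusion rules, *Comm. Math. Phys.* 173 (1995).

[T2] C. Teleman, Borel–Weil–Bott theory on the moduli stack of $G$-bundles over a curve, *Invent. Math.* 134 (1998).

[T3] C. Teleman, Some Hodge theory from Lie algebras, arXiv:math/0312156.

[Wa] N. Wallach, Invariant differential operators on a reductive Lie algebra and Weyl group representations, *J. Amer. Math. Soc.* 6 (1993).

[Wi] E. Witten, Chiral ring of Sp(N) and SO(N) supersymmetric gauge theory in four dimensions, arXiv:hep-th/0302194.

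[Z] P. Zusmanovich, Central extensions of current algebras, *Trans. Amer. Math. Soc.* 334 (1992).
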